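\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\law}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Necessary and sufficient conditions in the multivariate\\
central limit theorem for convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the distributions which are close to the normal one uniformly
over convex sets, with explicit constants free of the dimension. Up to a small
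mass, they are the middle terms of martingales with normal ends. An equivalent
condition is given by an affinity which is multiplicative on product measures.
Both criteria hold for every log-concave target. For sums of $n$ random vectors
with $d$ independent coordinates, we find the critical dimension. For random
signs, we show that the error is of exact order
$\min\{1,\sqrt d/n+\sqrt{\log(2d)/n}\}$, so that the central limit theorem
holds if and only if $d=o(n^2)$.
\end{abstract}

\section{Introduction and results}

Let $X_1,\dots,X_n$ be independent and identically distributed random vectors
in $\R^d$ with mean zero and covariance matrix $\mathbf I_d$, and let
$W_n:=n^{-1/2}\sum_iX_i$. Write $\N_d$ for the standard normal distribution
on $\R^d$, $\law(W)$ for the distribution of $W$, and $\mu\{f\}$ for
$\int f\,\mathrm d\mu$. Define
\[
\Delta(\mu,\nu):=\sup_A|\mu(A)-\nu(A)|,\qquad
\Delta_n:=\Delta\bigl(\law(W_n),\N_d\bigr),
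\]
where $A$ runs over the convex Borel sets. We ask when $\Delta_n$ tends to
zero if the dimension grows with $n$.

Sufficient conditions come from bounds of the form
$\Delta_n\le K\,\E|X_1|^3/\sqrt n$. G\"otze~\cite{Gtz} obtains $K$ of order
$d$. Bentkus~\cite{Ben} reduces the order to $d^{1/4}$, and
Rai\v c~\cite{Rai} derives $K=42d^{1/4}+16$, also for non-identically
distributed summands. The factor $d^{1/4}$ is the order of the maximal Gaussian
perimeter of a convex set (Ball~\cite{Bal}, Nazarov~\cite{Naz}). Recently,
Ling~\cite{Lin} and Zhilova~\cite{Zhi} have shown that $K$ can be taken to be
an absolute constant. Improving on Fang and Koike~\cite{FK}, Zhilova also
proves $\Delta_n\le C(\E|X_1|^4/n)^{1/2}$, and a bound of order $\sqrt{d/n}$
for independent coordinates.

These bounds are attained by specially chosen distributions, see \cite{CD,Zhi}.
For a given distribution, they do not decide whether the central limit theorem
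holds. The aim of this paper is to give conditions which do.

We begin with the case of independent coordinates, where the answers are
explicit. In the next two theorems, the coordinates of $X_1$ are independent
copies of a fixed random variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$.

\begin{theorem}\label{th:Lattice}
Let $\xi$ have a lattice distribution with $\E\xi^3=0$ and $\E\xi^6<\infty$.
There are constants $0<c<C<\infty$, depending only on this distribution, such
that for all $n$ and $d$,
\[
c\,r_{n,d}\le\Delta_n\le C\,r_{n,d},\qquad\text{where}\quad
r_{n,d}:=\min\biggl\{1,\ \frac{\sqrt d}{n}+\sqrt{\frac{\log(2d)}{n}}\biggr\}.
\]
\end{theorem}

This covers random signs, for which the bound in \cite{Zhi} requires $d=o(n)$.
The correct condition is $d=o(n^2)$: the normal approximation remains valid on
all convex sets when the dimension is far larger than the sample size.

\begin{theorem}\label{th:Crit}
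Let $s\ge1$ be an integer and $\E|\xi|^{2s+2}<\infty$. Suppose that the moments
of $\xi$ agree with those of $\N_1$ up to order $s+1$, but not at order $s+2$.
If $s\ge3$, assume also Cram\'er's condition
$\limsup_{t\to\infty}|\E e^{\mathrm it\xi}|<1$. Then, for any sequence $d=d_n$,
we have $\Delta_n\to0$ if and only if $d=o(n^s)$.
\end{theorem}

For $s=1$, the sufficiency is due to Zhilova~\cite{Zhi}, who also gives a
distribution for which the condition is necessary. Both theorems are proved in
Section~\ref{sc:CLT}.

Now we turn to general distributions. From here on, $\mu$ is an
\emph{arbitrary} probability measure on $\R^d$, and $\nu$ is a probability
measure with a log-concave density $p$, for example $\nu=\N_d$. Denote by
$\Omega$ the interior of $\{p>0\}$.

Perimeters enter the usual proofs because the indicator of a set is smoothed by
means of its signed distance function. Rai\v c~\cite{Rai} admits more general
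functions $\rho_A$, which are still non-expansive outside $A$. We replace this
requirement by convexity and exponential integrability. The perimeter then
becomes bounded. Call a polyhedron $A=\{\ell_1\le0,\dots,\ell_N\le0\}$, with
$N\ge1$ and non-constant affine functions $\ell_j$, \emph{admissible} if for
each $j$ there is a point $x_j\in\Omega$ with $\ell_j(x_j)=0$ and
$\ell_i(x_j)<0$ for all $i\ne j$.

\begin{theorem}\label{th:Perim}
For each admissible polyhedron $A$, there are weights $w_j>0$ such that
$\rho_A:=\max_jw_j\ell_j$ satisfies, for all $t\ge0$,
\begin{equation}\label{eq:Perim}
\nu\bigl\{e^{(\rho_A)_+}\bigr\}\le3,\qquad
\nu(\rho_A>-t)\le e^{2t}\,\nu(A^c),\qquad
\nu(\rho_A\le t)\le e^{2t/\nu(A)}\,\nu(A).
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sc:Perim}. To state the consequences, we
need the following notation.
\begin{itemize}
\item $\omega(t):=\sqrt{t\log(4/t)}$ and $\omega(0):=0$. This function is
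increasing on $[0,1]$.
\item $\mathscr F_d$ is the class of convex Lipschitz functions on $\R^d$,
with no restriction on the Lipschitz constant.
\item The \emph{martingale defect} $m(\mu\mid\nu)$ is the infimum of all
$\delta\in(0,1]$ for which there is an $\R^d$-valued martingale
$(M_1,M_2,M_3)$ satisfying the setwise inequalities
\begin{equation}\label{eq:Mart}
(1-\delta)\law(M_1)\le\nu,\qquad(1-\delta)\law(M_2)\le\mu,\qquad
(1-\delta)\law(M_3)\le\nu .
\end{equation}
\item The \emph{convex affinity} is
\[
\alpha(\mu\mid\nu):=\inf_{f,g\in\mathscr F_d}
\mu\{e^{g-f}\}^{1/2}\,\nu\{e^{2f}\}^{1/4}\,\nu\{e^{-2g}\}^{1/4}\in[0,1].
\]
If $f$ and $g$ ran over all measurable functions, this would be the Hellinger
affinity.
\end{itemize}
Our main result says that each of these two quantities governs $\Delta$.

\begin{theorem}\label{th:Main}
In every dimension, for every $\mu$ and every log-concave $\nu$ as above,
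\begin{align}
\tfrac12\,m(\mu\mid\nu)&\le\Delta(\mu,\nu)
 \le6\,\omega\bigl(m(\mu\mid\nu)\bigr),\label{eq:MainMart}\\
\tfrac12\bigl(1-\alpha(\mu\mid\nu)\bigr)&\le\Delta(\mu,\nu)
 \le16\bigl(-\log\alpha(\mu\mid\nu)\bigr)^{1/4}.\label{eq:MainAff}
\end{align}
Moreover, for any two such pairs,
\begin{equation}\label{eq:Tensor}
\alpha(\mu_1\otimes\mu_2\mid\nu_1\otimes\nu_2)
=\alpha(\mu_1\mid\nu_1)\,\alpha(\mu_2\mid\nu_2).
\end{equation}
\end{theorem}

Thus, random vectors of any dimensions are asymptotically normal on convex sets
if and only if their martingale defects relative to the normal distribution
tend to zero. No moments and no independence are assumed. For product measures,
we obtain a counterpart of Kakutani's criterion~\cite{Kak}, which stays
informative for discrete distributions.

\begin{corollary}
For a triangular array of such pairs $(\mu_{nj},\nu_{nj})$, we have
$\Delta(\bigotimes_j\mu_{nj},\bigotimes_j\nu_{nj})\to0$ if and only if
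$\sum_j\bigl(1-\alpha(\mu_{nj}\mid\nu_{nj})\bigr)\to0$.
\end{corollary}

\begin{remark}\label{rk:Pinsker}
Write $\preceq$ for the convex order and $D$ for the relative entropy. Suppose
that $\nu_-\preceq\mu\preceq\nu_+$. Jensen's inequality and the bound
$\log\nu\{e^f\}\ge\nu_\pm\{f\}-D(\nu_\pm\|\nu)$ give
$-4\log\alpha(\mu\mid\nu)\le D(\nu_-\|\nu)+D(\nu_+\|\nu)$. Hence
\eqref{eq:MainAff} contains an inequality of Pinsker type.
\end{remark}

\begin{example}
The exponents in the two upper bounds are optimal. Let $Z\sim\N_1$ and
$W:=Z\one(|Z|>h)$ with small $h>0$, so that $\Delta(\law(W),\N_1)$ is of order
$h$. We have $\E(Z\mid W)=W$. The difference $\E(Z-t)_+-\E(W-t)_+$ is at most
$h^2$ and vanishes for $|t|\ge h$. With $\sigma:=1-5h^2$ and $\phi$ the density
of $\N_1$,
\[
\E(Z-t)_+-\E(\sigma Z-t)_+=\int_\sigma^1\phi(t/y)\,\mathrm dy ,
\]
which is at least $h^2$ for $|t|\le h$. Therefore,
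$\law(\sigma Z)\preceq\law(W)\preceq\N_1$. Since $\sigma\law(\sigma Z)\le\N_1$,
Strassen's theorem~\cite{Str} gives $m\le5h^2$. Remark~\ref{rk:Pinsker} gives
$-\log\alpha=O(h^4)$.
\end{example}

Next, we have a smoothing inequality. Unlike the usual ones, it has no term
measuring the size of the noise.

\begin{theorem}\label{th:Smooth}
Let $W$ and $U$ be random vectors with any joint distribution. If
$\Delta(\law(W+kU),\nu)\le\delta\le1$ for $k=-1,1,2$, then
$\Delta(\law(W),\nu)\le22\,\omega(\delta)$.
\end{theorem}

For sums, there is a further criterion. Let $A^\eps$ denote the closed
$\eps$-neighborhood of $A$. The \emph{convex L\'evy--Prokhorov distance}
$\pi_n$ is the infimum of all $\eps>0$ such that
\[
\P(W_n\in A)\le\N_d(A^\eps)+\eps\quad\text{and}\quad
\N_d(A)\le\P(W_n\in A^\eps)+\eps
\]
for all closed convex $A$. The perimeter bound gives
$\Delta_n\le Cd^{1/4}\pi_n$. The dimension disappears if the sample is halved.

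\begin{theorem}\label{th:Prok}
For every distribution of $X_1$, every $d$ and every $n\ge2$,
\[
\pi_n\le\Delta_n\le
22\,\omega\bigl(\max\{\pi_{\lfloor n/2\rfloor},\pi_{\lceil n/2\rceil}\}\bigr).
\]
\end{theorem}

\begin{remark}
Theorems~\ref{th:Crit}, \ref{th:Main} and \ref{th:Prok} decide whether the
error tends to zero, but they do not determine its order. In particular, they
do not replace the bounds in \cite{Lin,Zhi}. The exact order in
Theorem~\ref{th:Lattice} needs a separate argument, which refines the proof of
\eqref{eq:Tensor}.
\end{remark}

\section{Derivation of the criteria}\label{sc:Crit}

In this section, we deduce Theorems~\ref{th:Main}--\ref{th:Prok} from
Theorem~\ref{th:Perim}. We often use Pr\'ekopa's theorem~\cite{Pre}:
integrating a log-concave function over some of its variables gives a
log-concave function. Define
\[
\mathscr G:=\bigl\{f\in\mathscr F_d;\ f\ge0,\ \nu\{e^f\}\le4\bigr\},\qquad
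\zeta:=\sup_{f\in\mathscr G,\ 0<\eta\le1/4}
\bigl|\mu\{f\wedge\eta\}-\nu\{f\wedge\eta\}\bigr|\le\tfrac14 .
\]

\begin{lemma}\label{lm:Transfer}
We have $\Delta(\mu,\nu)\le5\sqrt\zeta$.
\end{lemma}

\begin{proof}
Fix $0<\eta\le1/4$ and a convex Borel set $K$. Recall that the boundary of a
convex set is $\nu$-null.

First, we bound $\mu(K)$ from below, assuming $\nu(K)>0$. The set
$\Omega\cap\operatorname{Int}K$ is an increasing union of full-dimensional
polytopes. Each such polytope $A$, described by its facets, is admissible.
The function $f:=(\rho_A+\eta)_+$ is in $\mathscr G$ because $3e^{1/4}<4$.
Also, $\eta\one_{A^c}\le f\wedge\eta\le\eta\one(\rho_A>-\eta)$. By
\eqref{eq:Perim},
\[
\mu(K^c)\le\mu(A^c)\le e^{2\eta}\nu(A^c)+\zeta/\eta
\le\nu(A^c)+3\eta+\zeta/\eta .
\]
Letting $A$ increase, we get $\nu(K)-\mu(K)\le3\eta+\zeta/\eta$.

For the upper bound, assume that $K\ne\varnothing$ and $\nu(K)<1$.
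Approximating the closure of $K$ from outside, we may assume that
$K=\{\max_j\ell_j\le0\}$ is a polyhedron. If $\nu(K)<2\eta$, enlarge $K$ to a
set $\{\max_j\ell_j\le t\}$ of measure $2\eta$. Next, delete constraints one by
one as long as the measure stays the same, and call the result $A$. For each
remaining $j$, there is a point of $\Omega$ violating only the $j$-th
constraint. Joining it with a point of $\Omega\cap\operatorname{Int}A$, we see
that $A$ is admissible. For $f:=(\rho_A)_+\in\mathscr G$, we have
$\eta\one_A\le\eta-f\wedge\eta\le\eta\one(\rho_A\le\eta)$. Since
$\nu(A)\ge2\eta$,
\[
\mu(K)\le\mu(A)\le e^{2\eta/\nu(A)}\nu(A)+\zeta/\eta
\le\nu(A)+4\eta+\zeta/\eta\le\nu(K)+6\eta+\zeta/\eta .
\]
Choose $\eta=\sqrt{\zeta/6}$, or let $\eta\downarrow0$ if $\zeta=0$.
\end{proof}

Two observations help to estimate $\zeta$. Let $f\in\mathscr G$. If a measure
$\lambda\le\nu$ has mass at most $\delta\le1$, then by Jensen's inequality,
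\begin{equation}\label{eq:Small}
\lambda\{f\}\le\delta\log(4/\delta).
\end{equation}
Next, $f\wedge\eta=f-(f-\eta)_+$ is a difference of two members of
$\mathscr G$. Let $\mu_0\le\mu$ have mass at least $1-\delta$, and suppose that
$-a\le\mu_0\{g\}-\nu\{g\}\le b$ for both $g=f$ and $g=(f-\eta)_+$. Then
\begin{equation}\label{eq:Ramp}
\bigl|\mu\{f\wedge\eta\}-\nu\{f\wedge\eta\}\bigr|\le a+b+\delta/4 .
\end{equation}

The following lemma is a duality argument in the spirit of Strassen~\cite{Str}
and of Gozlan, Roberto, Samson and Tetali~\cite{GRST}. Put
$f^\eps(x):=\max_{|v|\le\eps}f(x+v)$ and $f_\eps(x):=\min_{|v|\le\eps}f(x+v)$.

\begin{lemma}\label{lm:Dual}
Let $\eps,\delta\ge0$ and $\tau>0$. Suppose that $\mu(A)\le\nu(A^\eps)+\delta$
and $\nu(A)\le\mu(A^\eps)+\delta$ for all closed convex $A$. Then there are a
compactly supported measure $\mu_0\le\mu$ and measures $\nu_\pm\le\nu$, with a
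common mass of at least $1-2\delta-\tau$, such that
\begin{equation}\label{eq:Dual}
\nu_-\{f_\eps\}\le\mu_0\{f\}\le\nu_+\{f^\eps\}
\qquad\text{for all }f\in\mathscr F_d .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\mu$ be the restriction of $\mu$ to a ball of measure at least
$1-\tau$. The triples $u=(u_0,u_+,u_-)$ of $[0,1]$-valued functions form a
weakly compact convex subset of $L^2(\bar\mu)\times L^2(\nu)^2$. For
$f,g\in\mathscr F_d$, let
\[
\Lambda(u;f,g):=\bar\mu\{(1-f+g)u_0\}+\nu\{f^\eps u_+\}-\nu\{g_\eps u_-\}.
\]
This is linear and weakly continuous in $u$, and convex in $(f,g)$. By Fan's
minimax theorem~\cite{Fan}, $\max_u\inf_{f,g}\Lambda=\inf_{f,g}\max_u\Lambda$.
Since $(1-f+g)_+\ge1-(f_+\wedge1)-((-g)_+\wedge1)$, we have
\[
\max_u\Lambda\ge1-\tau
-\int_0^1\bigl[\mu(f>t)-\nu(f^\eps>t)\bigr]\mathrm dt
-\int_0^1\bigl[\mu(g\le-t)-\nu(g_\eps\le-t)\bigr]\mathrm dt .
\]
The sets $\{f^\eps\le t\}$ and $\{g\le-t\}$ are closed and convex. Their
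$\eps$-neighborhoods lie in $\{f\le t\}$ and $\{g_\eps\le-t\}$, respectively.
Hence both integrands are at most $\delta$, and there is $u$ with
$\Lambda(u;f,g)\ge1-2\delta-\tau$ for all $f,g$.

Set $\mu_0:=u_0\bar\mu$ and $\nu_\pm:=u_\pm\nu$. Taking $f=g=0$ bounds the mass
of $\mu_0$. Multiplying $f$ or $g$ by a factor tending to infinity gives
\eqref{eq:Dual}. The choices $f=\pm1$ in \eqref{eq:Dual} show that the masses
agree.
\end{proof}

\begin{lemma}\label{lm:Aff}
If $f,g\in\mathscr G$ and $|f-g|\le1$, then
$\bigl(\mu\{f-g\}-\nu\{f-g\}\bigr)^2\le-104\log\alpha(\mu\mid\nu)$.
\end{lemma}

\begin{proof}
By symmetry, assume that $a:=\mu\{f-g\}-\nu\{f-g\}\in[0,2]$. For $x\ge0$ and
$|t|\le1$, we have $e^{tx}\le1+tx+t^2(e^x-1)$. Thus, for $0\le\theta\le1/2$,
\[
\nu\{e^{2\theta f}\}\le1+2\theta\nu\{f\}+12\theta^2,\qquad
\nu\{e^{-2\theta g}\}\le1-2\theta\nu\{g\}+12\theta^2 .
\]
Moreover, $\mu\{e^{\theta(g-f)}\}\le1-\theta\mu\{f-g\}+\theta^2$. Testing
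$\alpha$ with the pair $(\theta f,\theta g)$ gives
$2\log\alpha\le-\theta a+13\theta^2$. Take $\theta=a/26$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Main}]
For the lower bound in \eqref{eq:MainMart}, assume that
$\Delta:=\Delta(\mu,\nu)<1/2$. Apply Lemma~\ref{lm:Dual} with $\eps=0$,
$\delta=\Delta$ and a small $\tau$. After normalization, the measures
$\nu_-,\mu_0,\nu_+$ increase in the convex order. By Strassen's
theorem~\cite[Theorem~8]{Str}, they are the marginals of a martingale.
Thus, $m\le2\Delta+\tau$. Let $\tau\downarrow0$.

Now take a martingale satisfying \eqref{eq:Mart} with $\delta<1$, and put
$\mu_0:=(1-\delta)\law(M_2)$. For $g\in\mathscr G$, Jensen's inequality and
\eqref{eq:Small} give
\[
\nu\{g\}-\omega(\delta)^2\le(1-\delta)\E g(M_1)\le\mu_0\{g\}
\le(1-\delta)\E g(M_3)\le\nu\{g\}.
\]
By \eqref{eq:Ramp}, $\zeta\le\frac54\omega(\delta)^2$.
Lemma~\ref{lm:Transfer} yields the upper bound in \eqref{eq:MainMart}, which is
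trivial if $m=1$. For the same martingale and all $f,g\in\mathscr F_d$,
\begin{gather*}
\mu\{e^{g-f}\}\ge(1-\delta)e^{\E g(M_2)-\E f(M_2)}
\ge(1-\delta)e^{\E g(M_1)-\E f(M_3)},\\
\nu\{e^{2f}\}\ge(1-\delta)e^{2\E f(M_3)},\qquad
\nu\{e^{-2g}\}\ge(1-\delta)e^{-2\E g(M_1)} .
\end{gather*}
Hence $\alpha\ge1-m\ge1-2\Delta$, which is the lower bound in
\eqref{eq:MainAff}. Lemma~\ref{lm:Aff} with $g=(f-\eta)_+$ gives
$\zeta^2\le-104\log\alpha$. Since $5\cdot104^{1/4}<16$, the upper bound follows
from Lemma~\ref{lm:Transfer}.

It remains to prove \eqref{eq:Tensor}. The inequality ``$\le$'' follows by
testing with functions of the form $f_1(x)+f_2(y)$. For the converse, we argue
as in Maurey's tensorization of property $(\tau)$~\cite{Mau}. Take convex
Lipschitz functions $f(x,y)$ and $g(x,y)$ such that $e^{2f}$ and $e^{-2g}$ are
$\nu_1\otimes\nu_2$-integrable. Define
\[
F(x):=\tfrac12\log\nu_2\{e^{2f(x,\cdot)}\},\qquad
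G(x):=-\tfrac12\log\nu_2\{e^{-2g(x,\cdot)}\}.
\]
These functions are finite somewhere, hence finite everywhere and Lipschitz.
The function $F$ is convex by H\"older's inequality, and $G$ by Pr\'ekopa's
theorem. For each $x$,
\[
\mu_2\{e^{g(x,\cdot)-f(x,\cdot)}\}\ge\alpha(\mu_2\mid\nu_2)^2\,e^{G(x)-F(x)} .
\]
Integrate with respect to $\mu_1$ and test $\alpha(\mu_1\mid\nu_1)$ with
$(F,G)$. As $\nu_1\{e^{2F}\}=(\nu_1\otimes\nu_2)\{e^{2f}\}$ and
$\nu_1\{e^{-2G}\}=(\nu_1\otimes\nu_2)\{e^{-2g}\}$, this gives ``$\ge$''.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Smooth}]
We may assume that $\delta>0$. Put $Y_k:=W+kU$ and $R:=\log(4/\delta)$. Fix
$f\in\mathscr G$ and $0<\eta\le1/4$. Let $B$ be the event that $f(Y_k)\le R$
for $k=-1,1,2$. Since $\nu(f>t)\le4e^{-t}$, we have $\P(B^c)\le6\delta$.

Let $g=f$ or $g=(f-\eta)_+$. The sublevel sets of $g$ are convex, so
$|\E[g(Y_k)\wedge R]-\nu\{g\wedge R\}|\le\delta R$. Also,
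$\nu\{(g-R)_+\}\le\delta$. Therefore,
\[
-7\delta R-\delta\le\E[g(Y_k)\one_B]-\nu\{g\}\le\delta R .
\]
By convexity,
\[
2g(Y_1)-g(Y_2)\le g(W)\le\tfrac12\bigl(g(Y_1)+g(Y_{-1})\bigr),
\]
so that $-15\delta R-2\delta\le\E[g(W)\one_B]-\nu\{g\}\le\delta R$. Now
\eqref{eq:Ramp}, with $\mu_0:=\P(\{W\in\cdot\,\}\cap B)$, gives
$\zeta\le16\delta R+3.5\,\delta\le19\,\omega(\delta)^2$. Apply
Lemma~\ref{lm:Transfer}.
\end{proof}

In the next proof, two errors are separated by convexity, and each is absorbed
by the normal vector from the other half of the sample. Zhilova~\cite{Zhi} uses
this device to obtain a one-sided bound from Wasserstein couplings.

\begin{proof}[Proof of Theorem~\ref{th:Prok}]
The first inequality is clear. The second one is trivial unless the maximum is
less than some $\eps<0.01$. Fix such an $\eps$ and let $\nu=\N_d$. Write
$W_n=a_1V_1+a_2V_2$, where $V_1,V_2$ are the normalized sums of the two halves,
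$a_1^2+a_2^2=1$ and $a_i^2\ge1/3$. Apply Lemma~\ref{lm:Dual} to $\law(V_i)$
with $\delta=\tau=\eps$, obtaining $\mu_0^i$ and $\nu_\pm^i=u_\pm^i\nu$. Let
$\mu_0\le\law(W_n)$ be the image of $\mu_0^1\otimes\mu_0^2$ under
$(x,y)\mapsto a_1x+a_2y$. Its mass is at least $1-6\eps$.

Take $g\in\mathscr G$. Apply \eqref{eq:Dual} to
$x\mapsto\int g(a_1x+a_2y)\,\mu_0^2(\mathrm dy)$, and choose a maximizing shift
$v_1(x)$ measurably. Then apply \eqref{eq:Dual} to
$y\mapsto\int g(a_1x+a_1v_1(x)+a_2y)\,\nu_+^1(\mathrm dx)$. Do the same with
minimizing shifts. With independent $Z_1,Z_2\sim\nu$ and $Z:=a_1Z_1+a_2Z_2$,
this gives
\[
\E\bigl[g(Z+e_1'+e_2')\,q\bigr]\le\mu_0\{g\}\le\E g(Z+e_1+e_2).
\]
Here $e_i$ and $e_i'$ are functions of $Z_i$ of norm at most $a_i\eps$, and
$q:=u_-^1(Z_1)u_-^2(Z_2)\in[0,1]$ satisfies $\E q\ge1-6\eps$.

Let $e$ be a function of $Z_1$ with $|e|\le2a_1\eps$. Put $b:=e/a_2$, so that
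$|b|^2\le8\eps^2$. Conditioning on $Z_1$ gives
$\E g(Z+e)=\E[g(Z)\exp(\langle b,Z_2\rangle-|b|^2/2)]$. As $\nu\{g^2\}\le6$,
the Cauchy--Schwarz inequality yields
\[
|\E g(Z+e)-\nu\{g\}|\le\sqrt{6\bigl(\exp(8\eps^2)-1\bigr)}\le7\eps .
\]
The same holds with the indices exchanged. By convexity,
\begin{align*}
g(Z+e_1+e_2)&\le\tfrac12g(Z+2e_1)+\tfrac12g(Z+2e_2),\\
g(Z+e_1'+e_2')&\ge3g(Z)-g(Z-e_1')-g(Z-e_2').
\end{align*}
Estimating $\E[g(Z)(1-q)]$ by \eqref{eq:Small}, we obtain
\[
-18\eps\log\frac4{6\eps}-14\eps\le\mu_0\{g\}-\nu\{g\}\le7\eps .
\]
By \eqref{eq:Ramp}, $\zeta\le18\,\omega(\eps)^2$, because $18\log6>22.5$.
Apply Lemma~\ref{lm:Transfer} and let $\eps$ decrease.
\end{proof}

\section{Derivation of the bounds for independent coordinates}\label{sc:CLT}

In this section, we prove Theorems~\ref{th:Crit} and \ref{th:Lattice}. Let
$S_n$ denote the first coordinate of $W_n$, and let $\Phi$ be the distribution
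function of $\N_1$. We use the Hellinger bound on the total variation distance
of product measures,
\begin{equation}\label{eq:Hell}
\Delta(P^{\otimes d},\tilde P^{\otimes d})^2
\le d\int\Bigl(\sqrt{\mathrm dP}-\sqrt{\mathrm d\tilde P}\Bigr)^2 .
\end{equation}
Comparing both $a$ and $b$ with $b(1+Q)_+$, we also have
\begin{equation}\label{eq:Elem}
\bigl(\sqrt a-\sqrt b\bigr)^2\le2|a-b(1+Q)|+2bQ^2
\qquad(a,b\ge0,\ Q\in\R).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:Crit}]
Constants may depend on $\law(\xi)$. Let $\chi_n$ be the characteristic
function of $S_n$.

\emph{Necessity.} Take $g(x):=x^2/8$ and $f(x):=g(x)+(1+\cos(x+\beta))/4$.
Both are convex, and $\N_1\{e^f\}<4$. Choose a long interval around the origin
whose endpoints are zeros of $f-g$. Outside it, replace $f$ and $g$ by their
common tangents at the endpoints. The new functions satisfy the assumptions of
Lemma~\ref{lm:Aff}. Letting the interval grow and optimizing over $\beta$, we
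obtain
\[
-\log\alpha\bigl(\law(S_n)\mid\N_1\bigr)
\ge\frac{|\chi_n(1)-e^{-1/2}|^2}{16\cdot104}\ge cn^{-s}
\]
for large $n$. The last step holds because the first non-zero cumulant of $\xi$
beyond the variance has order $s+2$. By \eqref{eq:MainAff} and
\eqref{eq:Tensor}, $2\Delta_n\ge1-\exp(-cd/n^s)$.

\emph{Sufficiency.} By Bhattacharya and Ranga
Rao~\cite[Theorems~9.9 and 9.10]{BR}, there is $c_0>0$ such that for
$|t|\le c_0\sqrt n$,
\begin{equation}\label{eq:Edge}
\chi_n(t)=e^{-t^2/2}\bigl(1+P_n(\mathrm it)\bigr)+R_n(t),\qquad
|R_n(t)|+|R_n'(t)|\le Cn^{-s}e^{-ct^2}.
\end{equation}
Here $P_n$ is a real polynomial of bounded degree. Its coefficients are
$O(n^{-s/2})$, since the cumulants of orders $3,\dots,s+1$ vanish.

Following Esseen~\cite{Ess}, we smooth with a kernel of bounded spectrum. Let
$V$ be independent of $S_n$, with density proportional to $(\sin(x/6)/x)^6$.
Then $\E V^4<\infty$, and the characteristic function $v$ of $V$ vanishes
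outside $[-1,1]$. Put $b:=c_0n^{\max\{s,2\}/4}$. For $k\in\{-1,1,2\}$, let $q$
be the density of $S_n+kV/b$. Define
\[
r(t):=\chi_n(t)\,v(kt/b)
-e^{-t^2/2}\bigl(1+P_n(\mathrm it)\bigr)
\Bigl(1-\frac{k^2t^2\,\E V^2}{2b^2}\Bigr).
\]
This is the Fourier transform of $q-\phi(1+Q)$, where $Q$ is a real polynomial
of bounded degree with coefficients $O(n^{-s/2})$.

We claim that $\|r\|_{L^2}+\|r'\|_{L^2}=O(n^{-s})$. On $|t|\le c_0\sqrt n$,
this follows from \eqref{eq:Edge}, the Taylor expansions of $v$ and $v'$, and
$b^{-4}=O(n^{-s})$. On $|t|>c_0\sqrt n$, the second term of $r$ and its
derivative are exponentially small in $L^2$. There, the first term vanishes if
$s\le2$. If $s\ge3$, it is supported in $[-b,b]$, and by Cram\'er's condition
it is exponentially small along with its derivative. This proves the claim.

By the Cauchy--Schwarz inequality and Plancherel's theorem,
$\int|q-\phi(1+Q)|=O(n^{-s})$. Now \eqref{eq:Elem} gives
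$\int(\sqrt q-\sqrt\phi)^2=O(n^{-s})$. Let $U$ be independent of $W_n$, with
independent coordinates distributed as $V/b$. By \eqref{eq:Hell},
$\Delta(\law(W_n+kU),\N_d)\le C\sqrt{d/n^s}$. Theorem~\ref{th:Smooth} completes
the proof.
\end{proof}

The upper bound in Theorem~\ref{th:Lattice} rests on the following result.
Until the end of its proof, $c$ and $C$ denote absolute constants,
$\|\cdot\|$ is the norm in $L^2(\N_1)$, and $T:=\sqrt{2\log(2d)}>1$.

\begin{proposition}\label{pr:Product}
Let $h>0$ and let $\mu$ be a probability measure on $\R$ such that
\begin{equation}\label{eq:H}
|\mu\{f\}-\N_1\{f\}|\le h^2\,\N_1\{|f''|\}
\qquad\text{for all bounded }f\in C^2(\R).
\end{equation}
Then $\Delta(\mu^{\otimes d},\N_d)\le C(h^2\sqrt d+hT)$.
\end{proposition}

We may and do assume that $h^2\sqrt d+hT$ is below a small absolute constant.
In particular, $h$ is small and $dh^4\le1$. We need three lemmas. In the first
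two, $f=e^{-u}$, where $u\ge0$ is a convex function in $C^2(\R)$ with bounded
$u'$ and $u''$.

\begin{lemma}\label{lm:Second}
Let $M>0$ and $B:=\{f\notin[M/2,2M]\}$. Then
$\N_1\{|f''|\}\le C\|f-M\|+C\,\N_1\{fu'^2\one_B\}$.
\end{lemma}

\begin{proof}
Integration by parts gives $|\N_1\{g''\}|\le\sqrt2\,\|g-a\|$ for every constant
$a$, if $g$ has two bounded derivatives. Since $f''=f(u'^2-u'')$ and $u''\ge0$,
we have $|f''|\le2fu'^2-f''$. It therefore remains to bound
$\N_1\{fu'^2\one_{B^c}\}$. Put $y:=4f/M$ and $g:=M/(1+y)$. Then
$|g-M/5|\le4|f-M|$ and
\[
g''=\frac{4fu''}{(1+y)^2}+4fu'^2\,\frac{y-1}{(1+y)^3}.
\]
The first term is non-negative. The last fraction is at least $-1$ everywhere,
and at least $c$ off $B$, where $2\le y\le8$. Integrating with respect to
$\N_1$ gives the required bound.
\end{proof}

\begin{lemma}\label{lm:Step}
There is an absolute constant $0<\kappa<1$ with the following property. If
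$|u'|\le\kappa/h$, $M:=\N_1\{f\}$ and $H:=\|\sqrt f-\sqrt M\|$, then
\begin{align}
\mu\{\sqrt f\}&\le(1+Ch^4)\sqrt M-H^2/8,\label{eq:StepA}\\
|\mu\{f\}-M|&\le C\bigl(h^2H+hH^2+hT\,\mu(f\le h^2)+h/d\bigr).\label{eq:StepB}
\end{align}
\end{lemma}

\begin{proof}
On the set $B$ from Lemma~\ref{lm:Second}, we have
\begin{equation}\label{eq:OnB}
f\le C\bigl(\sqrt f-\sqrt M\bigr)^2\le C(f-M)^2/M .
\end{equation}
Apply \eqref{eq:H}, Lemma~\ref{lm:Second} and \eqref{eq:OnB} with $\sqrt f$ and
$\sqrt M$ in place of $f$ and $M$. Since
$\N_1\{\sqrt f\}=\sqrt M-H^2/(2\sqrt M)$, we get
\[
\mu\{\sqrt f\}\le\sqrt M-\frac{H^2}{2\sqrt M}+Ch^2H
+\frac{C\kappa^2H^2}{\sqrt M}.
\]
Choose $\kappa$ with $C\kappa^2\le1/4$. Then \eqref{eq:StepA} follows from
$Ch^2H\le H^2/(8\sqrt M)+2C^2h^4\sqrt M$ and $M\le1$.

For \eqref{eq:StepB}, apply \eqref{eq:H} and Lemma~\ref{lm:Second} to $f$,
noting that $\|f-M\|\le2H$. We have to estimate $h^2\N_1\{fu'^2\one_B\}$. By
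\eqref{eq:OnB}, the set $\{|u'|\le h^{-1/2}\}$ contributes at most $ChH^2$.
The set $\{u'>h^{-1/2}\}$ is empty or a half-line $(b,\infty)$, where $b$ is
finite because $u\ge0$. In the latter case, it contributes at most
\[
h\,\phi(b_+)\int_b^\infty fu'\,\mathrm dx\le h\,\phi(b_+).
\]
If $b_+>T$, this is at most $h/d$. Let $b_+\le T$. Since $d\le h^{-4}$ and $h$
is small, $h^{-1/2}/T\ge2\log(1/h)$. Hence $f\le h^2$ on $[b_++1/T,\infty)$.
Apply \eqref{eq:H} to a function which rises from $0$ to $1$ on
$[b_++1/T,\,b_++2/T]$, with second derivative bounded by $CT^2$. As $hT$ is
small,
\[
\mu(f\le h^2)\ge\frac{\phi(b_++3/T)}{T}-Ch^2T\phi(b_+)
\ge\frac{c\,\phi(b_+)}{T}.
\]
The set $\{u'<-h^{-1/2}\}$ is treated symmetrically.
\end{proof}

The third lemma adapts Nazarov's argument~\cite{Naz}, with rays in coordinate
directions in place of normal rays.

\begin{lemma}\label{lm:Rays}
Let $\rho$ be the maximum of finitely many distinct affine functions $\ell_j$
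with $\max_i|\partial_i\ell_j|=1$. Then the distribution of $\rho$ under $\N_d$
has a density bounded by $T+2$.
\end{lemma}

\begin{proof}
Assign to each $j$ one of the $2d$ signed coordinate vectors $e$ with
$\partial_e\ell_j=1$. Let $B_e$ be the set where the maximum is attained by an
index assigned to $e$. Up to null sets, these sets partition $\R^d$. No
$\ell_j$ grows at a rate above one in the direction $e$. Therefore, each line
in this direction meets $B_e$ in a set $\{\langle x,e\rangle\ge b\}$,
$b\in[-\infty,\infty]$, on which $\rho$ has slope one. From
$\phi(y)\le(1+y_+)(1-\Phi(y))$, we get for all $y\ge b$
\[
\phi(y)\le(T+1)\bigl(1-\Phi(b)\bigr)+\phi(T).
\]
Integrating over the lines gives, for every interval $I$,
\[
\N_d\bigl(B_e\cap\{\rho\in I\}\bigr)
\le|I|\bigl[(T+1)\,\N_d(B_e)+\phi(T)\bigr].
\]
Sum over $e$ and use $2d\,\phi(T)\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Product}]
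Let $F=e^{-u}$, where $u\ge0$ is convex on $\R^d$ and $(\kappa/h)$-Lipschitz in
each coordinate. We first show that
\begin{equation}\label{eq:F}
|\mu^{\otimes d}\{F\}-\N_d\{F\}|\le C(h^2\sqrt d+hT).
\end{equation}
By mollification, assume that $u$ is smooth with bounded second derivatives.
Let $Y_1,\dots,Y_d$ be independent with distribution $\mu$, and let $\E_j$
denote the conditional expectation given $Y_1,\dots,Y_j$. As in Lindeberg's
method, put
\[
M_j:=\int F(Y_1,\dots,Y_j,z)\,\N_{d-j}(\mathrm dz)\in(0,1],
\qquad j=0,\dots,d.
\]
Given $Y_1,\dots,Y_j$, we have $M_{j+1}=f_j(Y_{j+1})$ with $\N_1\{f_j\}=M_j$.
The function $f_j$ is log-concave by Pr\'ekopa's theorem. Differentiating under
the integral shows that it meets the other assumptions of Lemma~\ref{lm:Step}.
Denote the corresponding value of $H$ by $H_j$. By \eqref{eq:StepA},
\[
\E_j\sqrt{M_{j+1}}\le(1+Ch^4)\sqrt{M_j}-H_j^2/8 .
\]
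Since $dh^4\le1$, it follows that
\begin{equation}\label{eq:Budget}
\sum_{j<d}\E H_j^2\le C,\qquad
\E_jM_d\le\E_j\sqrt{M_d}\le C\sqrt{M_j}.
\end{equation}
Let $\tau$ be the first $j$ with $M_j\le h^2$, or $\tau:=d$ if there is none.
The second estimate in \eqref{eq:Budget} gives $|\E M_d-\E M_\tau|\le Ch$. The
events $\{j<\tau,\ M_{j+1}\le h^2\}$ are disjoint, so \eqref{eq:StepB} gives
\[
|\E M_\tau-M_0|\le\sum_{j<d}\E\bigl[\one(j<\tau)\,|\mu\{f_j\}-M_j|\bigr]
\le C\Bigl(h^2\sum_{j<d}\E H_j+h\sum_{j<d}\E H_j^2+hT+h\Bigr).
\]
By \eqref{eq:Budget} and the Cauchy--Schwarz inequality,
$\sum_j\E H_j\le C\sqrt d$. This proves \eqref{eq:F}.

Approximating convex sets from inside and outside, it suffices to consider
polyhedra $A=\{\rho\le0\}$ with $\rho$ as in Lemma~\ref{lm:Rays}. Put
$L:=\kappa/(2h)$, $F:=e^{-L\rho_+}$ and $G:=e^{-(L\rho+1)_+}$. Since $G<1/2$
off $A$,
\[
2G^2-G\le\one_A\le F .
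\]
By Lemma~\ref{lm:Rays}, the $\N_d$-integrals of the two outer functions differ
from $\N_d(A)$ by at most $2(T+2)/L\le ChT$. Apply \eqref{eq:F} to $F$, $G$
and $G^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Lattice}]
Constants may again depend on $\law(\xi)$. The variable $S_n$ takes values in a
translate $\Gamma$ of $h\mathbb Z$, where $h\sqrt n$ is the maximal span of
$\xi$. Since $\Delta_n$ is at least the largest atom of $S_n$, finitely many
values of $n$ can be absorbed in the constants. Thus, assume that $h\le1/2$.

\emph{Upper bound.} Let $Z\sim\N_1$. If $Z$ falls in a cell $I=[x,x+h]$ with
$x\in\Gamma$ and $I\subseteq[-1/h,1/h]$, move it at random to an endpoint,
preserving the conditional mean. Otherwise, leave it unchanged. Let $\mu$ be
the resulting distribution. On such a cell, the error of linear interpolation
of $f$ is at most $\frac h4\int_I|f''|$, and $\N_1(I)\le eh\min_I\phi$. Hence
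$\mu$ satisfies \eqref{eq:H}. Moreover, for $x\in\Gamma$ with $|x|\le1/(2h)$,
\[
\mu(\{x\})=\int\phi(x+y)\,(1-|y|/h)_+\,\mathrm dy
=h\phi(x)\bigl(1+O(h^2(1+x^2))\bigr).
\]
By the local Edgeworth expansion with six moments~\cite[Theorem~22.1]{BR},
\[
\sum_{x\in\Gamma}\bigl|\P(S_n=x)-h\phi(x)(1+Q_n(x))\bigr|=O(n^{-2}),
\]
where $Q_n$ is a polynomial of bounded degree. Its coefficients are $O(1/n)$
because $\E\xi^3=0$. In particular, both $\mu$ and $\law(S_n)$ give mass
$O(n^{-2})$ to $\{|x|>1/(2h)\}$. At the remaining points, compare both with
$h\phi(x)$ by means of \eqref{eq:Elem}. It follows that their squared Hellinger
distance is $O(n^{-2})$. By \eqref{eq:Hell},
$\Delta(\law(W_n),\mu^{\otimes d})\le C\sqrt d/n$.
Proposition~\ref{pr:Product} now gives the upper bound.

\emph{Lower bound.} If convex sets $A\subseteq A'$ contain the same points of
$\Gamma^d$, then $2\Delta_n\ge\N_d(A'\setminus A)$. We use two such pairs. Let
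$Z\sim\N_d$.

The median $t_0$ of $\max_jZ_j$ satisfies $1-\Phi(t_0)\asymp1/d$ and
$1+t_0\asymp T$, so that $\phi(t_0)\asymp T/d$. Hence the density
$d\phi\Phi^{d-1}$ of the maximum is at least $cT$ on $[t_0-1/T,\,t_0+1/T]$.
Take $x\in\Gamma$ with $x\le t_0<x+h$. The sets $A=(-\infty,x]^d$ and
$A'=(-\infty,x+h)^d$ give $\Delta_n\ge c\min\{1,hT\}$.

Next, let $r(y):=(y-x)(x+h-y)$ on each cell $[x,x+h]$, $x\in\Gamma$, and
$R(z):=\sum_jr(z_j)$. The function $y^2+r(y)$ interpolates $y^2$ linearly
between the points of $\Gamma$, so it is convex. We may therefore take
\[
A=\{z;\ |z|^2+R(z)\le t\},\qquad A'=\{z;\ |z|^2\le t\}.
\]
Since $0\le R\le dh^2/4$ and $\E R(Z)\ge cdh^2$, there is $c_1>0$ with
$\P(R(Z)\ge c_1dh^2)\ge2c_1$. By Chebyshev's inequality, there is a constant
$K$ with $\P(||Z|^2-d|>K\sqrt d)\le c_1$. Averaging over
$t\in[d-K\sqrt d,\,d+(K+1)\sqrt d]$, we find $t$ with
\[
\N_d(A'\setminus A)=\P\bigl(|Z|^2\le t<|Z|^2+R(Z)\bigr)
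\ge\frac{c_1\min\{\sqrt d,\,c_1dh^2\}}{(2K+1)\sqrt d}.
\]
Thus, $\Delta_n\ge c\min\{1,h^2\sqrt d\}$, and the proof is complete.
\end{proof}

\section{Derivation of the bound on the weighted perimeter}\label{sc:Perim}

In this section, we prove Theorem~\ref{th:Perim}. The weights minimize the sum
of a weighted perimeter and an exponential moment. As in semi-discrete optimal
transport~\cite{AHA}, the optimality conditions give one equation for each
convex cell of a maximum of affine functions. On each cell, log-concavity
reduces the problem to dimension one. We use the standard fact that an
integrable log-concave function with positive integral is bounded by
$Ce^{-c|x|}$ for some $c,C>0$.

\begin{proof}[Proof of Theorem~\ref{th:Perim}]
Normalize so that $|\nabla\ell_j|=1$. With $\mathscr H^{d-1}$ denoting the
Hausdorff measure, let
\[
\sigma_j:=\int_{A\cap\{\ell_j=0\}}p\,\mathrm d\mathscr H^{d-1}<\infty .
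\]
Considering a neighborhood of $x_j$, we see that $\sigma_j$, $\nu(A)$ and
$\nu(\ell_j>0)$ are all positive. For $w\in(0,\infty)^N$, define
\[
J(w):=\sum_{j=1}^N\frac{\sigma_j}{w_j}
+\nu\Bigl\{\exp\Bigl(\max_j\,w_j(\ell_j)_+\Bigr)\Bigr\}.
\]
This function is lower semicontinuous by Fatou's lemma, and finite for small
$w$. It tends to infinity if some $w_j$ tends to zero or to infinity. Hence it
has a minimizer $w$. Put $\rho:=\max_jw_j\ell_j$ and
$B_j:=\{\rho=w_j\ell_j\}$. The cells $B_j$ are convex and cover $\R^d$. They
overlap in null sets, because the functions $w_j\ell_j$ are distinct.

Each function $e^{w_j\ell_j}p$ is integrable and log-concave, so it decays
exponentially. Thus, $J$ is finite near $w$ and can be differentiated at $w$
under the integral sign. The equation $w_j\,\partial_jJ(w)=0$ reads
\begin{equation}\label{eq:Balance}
\frac{\sigma_j}{w_j}=\int_{B_j\setminus A}\rho\,e^{\rho}\,\mathrm d\nu .
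\end{equation}
On $B_j$, the function $\rho$ is affine. The image of $\nu|_{B_j}$ under $\rho$
has the density
\[
q_j(t):=\frac1{w_j}\int_{B_j\cap\{w_j\ell_j=t\}}p\,\mathrm d\mathscr H^{d-1}.
\]
By Pr\'ekopa's theorem, both $q_j$ and $G_j(t):=\int_t^\infty q_j$ are
log-concave. Since $x_j$ is an interior point of $B_j\cap\Omega$, the function
$q_j$ is positive near zero, hence continuous there. Since
$B_j\cap\{\ell_j=0\}=A\cap\{\ell_j=0\}$, we have $q_j(0)=\sigma_j/w_j$. Put
$\lambda_j:=q_j(0)/G_j(0)$. The concave function $\log G_j$ lies below its
tangent at zero, that is,
\begin{equation}\label{eq:Tail}
G_j(t)\le G_j(0)\,e^{-\lambda_jt}\qquad\text{for all }t\in\R .
\end{equation}
If $\lambda_j>1$, then \eqref{eq:Balance} and \eqref{eq:Tail} give
\[
\lambda_jG_j(0)=\int_0^\infty te^tq_j(t)\,\mathrm dt
=\int_0^\infty(1+t)e^tG_j(t)\,\mathrm dt
\le\frac{\lambda_j\,G_j(0)}{(\lambda_j-1)^2}.
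\]
Therefore, $\lambda_j\le2$ for every $j$. Consequently, the weighted perimeter
satisfies
\begin{equation}\label{eq:WPerim}
\sum_j\frac{\sigma_j}{w_j}=\sum_jq_j(0)\le2\sum_jG_j(0)=2\nu(A^c)\le2 .
\end{equation}

The three assertions in \eqref{eq:Perim} now follow. For the first one, combine
\eqref{eq:Balance} and \eqref{eq:WPerim} with $e^t\le1+te^t$. For the second
one, \eqref{eq:Tail} gives
$\nu(\rho>-t)=\sum_jG_j(-t)\le e^{2t}\nu(A^c)$. Finally, $\rho$ is convex, so
the function $t\mapsto\nu(\rho\le t)$ is log-concave by Pr\'ekopa's theorem. At
zero, its value is $\nu(A)$ and its derivative is $\sum_jq_j(0)\le2$. Bounding
its logarithm by the tangent at zero gives the third assertion.
\end{proof}

\end{document}
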